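\documentclass[a4paper]{article}

\usepackage{amsmath,amssymb,amsthm,indentfirst}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\av}[2]{\left\langle #1\right\rangle_{#2}}

\begin{document}

\title{Dilation type inequalities for lacunary Fourier series and the optimal exponent in Zygmund's uniqueness theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the optimal exponents in estimates of how small a lacunary Fourier series can be on a measurable set $E$.
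If each nonzero integer is a difference of two frequencies in boundedly many ways, we prove that
$\|f\|_2^2\le\exp(C|E|^{-1-\alpha})\int_E|f|^2$ for every $\alpha>0$.
Nazarov's theorem gives this with $2+\alpha$ in place of $1+\alpha$, and the exponent $1$ cannot be lowered.
For Hadamard lacunary series and Rademacher Fourier series we obtain the sharp bound $\exp(C\log^2(2/|E|))$.
The proofs use the dilation inequality as an isoperimetric inequality for sublevel sets, together with a new infinitesimal form of the Tur\'an--Nazarov inequality.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Lambda\subset\Z$ satisfy Zygmund's condition with a constant $R\ge1$, which means that
\begin{align}\label{zygmund}
\#\{(\lambda,\lambda')\in\Lambda^2 ~|~ \lambda-\lambda'=r\}\le R\qquad\text{for every } r\ne0,
\end{align}
and let $L^2_\Lambda$ be the space of square integrable functions on $\T=\R/\Z$ with spectrum in $\Lambda$.
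Zygmund \cite{Z} showed that for every measurable $E\subset\T$ of positive measure,
\begin{align}\label{uniq}
\|f\|_2^2\le C(\Lambda,E)\int_E|f|^2,\qquad f\in L^2_\Lambda .
\end{align}
In particular, a nonzero $f\in L^2_\Lambda$ cannot vanish on $E$.
His argument does not bound $C(\Lambda,E)$ in terms of the Lebesgue measure $|E|$. Such a bound was found in 1993.

\begin{Thm}[Nazarov {\cite[Chapter 3]{N1}}]\label{Nazarov}
Under \eqref{zygmund}, for every $\alpha>0$ the inequality \eqref{uniq} holds with the constant $\exp(C(\alpha,R)|E|^{-2-\alpha})$.
\end{Thm}

Simple examples, recalled in section \ref{final}, show that the constant can be as large as $\exp(c/|E|)$.
The correct exponent therefore lies between $1$ and $2$.

A similar gap appears under stronger assumptions.
For Rademacher Fourier series, viewed as functions of the signs and of the point of $\T$, Nazarov, Nishry and Sodin \cite{NNS} proved the analogue of \eqref{uniq} with the constant $\exp(C\log^6(2/|E|))$.
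They pointed out that the power $6$ is not optimal and that no power below $2$ is possible.
For Hadamard lacunary series, a bound of this type with a large power of the logarithm is, as far as we recall, contained in Nazarov's unpublished notes \cite{N2}, which we do not use.
These are the best earlier estimates known to us.

The proofs in \cite{N1} and \cite{NNS} have three steps.
Small shifts of $f$ are almost linearly dependent. Hence $f$ is locally close to an exponential polynomial of some order $n$. The Tur\'an--Nazarov inequality then spreads the smallness of $f$ to a larger set.
In Theorem \ref{Nazarov} the order $n$ is about $R/|E|$. Each application of this scheme costs a factor at least exponential in $n$, but may enlarge the set by a proportion of only about $1/n$. This accounts for the exponent $2$.

We close both gaps. The first main result is the following.

\begin{Thm}\label{MT1}
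For every $\alpha>0$ there is a constant $C_\alpha$ with the following property.
If $\Lambda$ satisfies \eqref{zygmund}, $f\in L^2_\Lambda$ and $E\subset\T$ has positive measure, then
\[
\|f\|_2^2\le\exp\left(C_\alpha\left(\frac{R}{|E|}\right)^{1+\alpha}\right)\int_E|f|^2 .
\]
\end{Thm}

\begin{Thm}\label{MT2}
Consider either of the following situations.

{\bf Case 1.} $\m$ is the Lebesgue measure on $\T$ and $f\in L^2_\Lambda$, where $\Lambda=\{0\}\cup\{\pm n_k\}_{k\ge1}$ and the positive integers $n_k$ satisfy $n_{k+1}\ge qn_k$ for some $q>1$.

{\bf Case 2.} $\m$ is the product probability measure on $\Omega\times\T$ and $f(\omega,\theta)=\sum_{k\in\Z}c_k\xi_k(\omega)e^{2\pi ik\theta}$, where $(c_k)\in\ell^2$ and the $\xi_k$ are independent uniform signs on $\Omega$.

Then every measurable set $E$ with $\m(E)>0$ satisfies
\[
\int|f|^2\,d\m\le\exp\left(C\log^2\frac{2}{\m(E)}\right)\int_E|f|^2\,d\m ,
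\]
where $C$ depends only on $q$ in Case 1 and is absolute in Case 2.
\end{Thm}

The exponent $1$ in Theorem \ref{MT1} and the power $2$ in Theorem \ref{MT2} cannot be decreased.
We do not know whether $\alpha=0$ is allowed in Theorem \ref{MT1}.

Our approach comes from dilation inequalities.
For a Borel subset $S$ of a bounded interval $I$ and $\varepsilon\in(0,1)$, let $S_\varepsilon$ be the union of $S$ with all intervals $J\subset I$ such that $|J\cap S|>(1-\varepsilon)|J|$.
The dilation inequality of \cite{NSV}, \cite{BN} and \cite{F}, in the case of the uniform measure on $I$, reads
\begin{align}\label{dilation}
|S_\varepsilon|\ge\min\left\{|I|,\frac{|S|}{1-\varepsilon}\right\}.
\end{align}
Tsuji \cite{T} differentiates such inequalities at $\varepsilon=0$, treats the result as an isoperimetric inequality, and integrates it over the sublevel sets of a function.
The function then enters only through the slope of its measured Remez function, that is, the rate at which the level must be raised to make up for an infinitesimal dilation.
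We apply this idea to the problem above: a small gain of measure should be paid for by a proportionally small increase of $\log|f|$.

To measure this rate, put
\[
\psi(y):=\frac{1}{1+\log y}\quad(y>1),\qquad \psi(y):=0\quad(0\le y\le1).
\]
Then
\[
\int\psi(|f|)\,d\m=\int_0^\infty\frac{\m(\{1<|f|\le e^s\})}{(1+s)^2}\,ds
\]
serves as the boundary measure of the set $\{|f|\le1\}$.
Let $\E_n$ be the set of functions $\sum_{j=1}^nc_je^{i\lambda_jt}$ on $\R$ with $c_j\in\mathbb{C}$ and $\lambda_j\in\R$.
The Tur\'an--Nazarov inequality (Theorem \ref{Turan}) gives no slope for this class, because its constant $A^{n-1}$ remains as $\varepsilon\to0$.
The next theorem supplies one. Here $\frac12I$ is the interval concentric with $I$ of half the length.

\begin{Thm}\label{MT0}
There is an absolute constant $C_0$, and for every $\alpha\in(0,1)$ a constant $D_\alpha$, such that for every $p\in\E_n$ and every bounded interval $I$, either $\sup_{\frac12I}|p|\le C_0n$ or
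\[
|I\cap\{|p|\le1\}|\le D_\alpha n^{1+\alpha}\int_{I\cap\{|p|\le(2A)^n\}}\psi(|p(t)|)\,dt .
\]
\end{Thm}

Section \ref{prelim} collects facts on exponential polynomials.
Section \ref{local} proves Theorem \ref{MT0} by an induction in which the shift argument is applied to $p$ itself.
Section \ref{global} contains the proofs of Theorems \ref{MT1} and \ref{MT2}.
Section \ref{final} gives integral inequalities for $\log|f|$ and the examples showing optimality.

\section{Preliminaries for exponential polynomials}\label{prelim}

We write $B(y,r):=[y-r,y+r]$ and $\av{g}{I}:=|I|^{-1}\int_Ig$.
The letter $C$ denotes constants which may change from line to line. They are absolute unless we say otherwise.

\subsection{Dilation and pointwise bounds}

\begin{Thm}[Nazarov {\cite[Chapter 1]{N1}}]\label{Turan}
There is an absolute constant $A\ge2$ such that for every $p\in\E_n$, every bounded interval $I$ and every $S\subset I$ of positive measure,
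\[
\sup_I|p|\le\left(\frac{A|I|}{|S|}\right)^{n-1}\sup_S|p| .
\]
\end{Thm}

In particular, $|p|\le(2A)^n$ on the dilation $S_{1/2}$ of $S=I\cap\{|p|\le1\}$. By \eqref{dilation},
\begin{align}\label{doubling}
|I\cap\{|p|\le(2A)^n\}|\ge\min\{|I|,\,2|I\cap\{|p|\le1\}|\}.
\end{align}

Let $U$ be the span of $n$ distinct exponentials $e^{i\lambda_jt}$ with $\lambda_j\in\R$. For $y\in I$ put
\[
k_I(y):=\sup\left\{|p(y)|^2 ~\Big|~ p\in U,\ \int_I|p|^2\le1\right\}.
\]
Then $k_I=\sum_j|u_j|^2$ for any orthonormal basis $(u_j)$ of $U$ in $L^2(I)$, so $\int_Ik_I=n$.
Since $U$ is translation invariant, $k_{I+a}(y+a)=k_I(y)$.
The first two estimates below are known (see \cite{BE}, \cite{E}), and we include short proofs.

\begin{Lem}\label{pointwise}
There are absolute constants $C_0,C_1\ge2$ such that the following hold.
\begin{itemize}
\item[(i)] $k_I(y)\le n/\dist(y,\partial I)$.
\item[(ii)] $\sup_I|p|^2\le C_1n^2\av{|p|^2}{I}$ for every $p\in\E_n$.
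\item[(iii)] If $p\in\E_n$ and $|I\cap\{|p|>1\}|\le|I|/(8n)$, then $\sup_{\frac12I}|p|\le C_0n$.
\end{itemize}
\end{Lem}

\begin{proof}
(i) Let $r=\dist(y,\partial I)$. Some $z\in[0,r]$ satisfies $k_{[0,r]}(z)\le n/r$. The translation taking $z$ to $y$ maps $[0,r]$ into $I$.

(ii) Let $G_\ell$ be the Gram matrix of the exponentials in $L^2([0,\ell])$. Then $\frac{d}{d\ell}\log\det G_\ell=k_{[0,\ell]}(\ell)$, which is non-increasing in $\ell$ by translation invariance.
For $p\in U$ we have $|p|^2\le4\int_0^{1/2}|p|^2$ on a subset of $[0,1/2]$ of measure at least $1/4$.
Theorem \ref{Turan} thus gives $G_1\le(4A)^{2n}G_{1/2}$ as quadratic forms, and hence
\[
\tfrac12k_{[0,1]}(1)\le\log\det G_1-\log\det G_{1/2}\le2n^2\log(4A).
\]
The class $\E_n$ is invariant under affine changes of variable, and each point of $I$ is an endpoint of a subinterval of length $|I|/2$. This proves (ii).

(iii) We may assume $I=[0,4]$. Let $H=I\cap\{|p|>1\}$ and $J_a=[a,a+3]$. Since
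\[
\int_0^1\int_{H\cap J_a}k_{J_0}(y-a)\,dy\,da\le n|H|\le\frac12,
\]
some $a\in[0,1]$ satisfies $\int_{H\cap J_a}k_{J_a}\le1/2$.
Then $\int_{J_a}|p|^2\le3+\frac12\int_{J_a}|p|^2$. Now apply (ii) on $J_a\supset[1,3]$.
\end{proof}

\subsection{Local approximation of functions with almost dependent translates}

Let $\Omega$ be a probability space, possibly a single point, and let $\m$ be the product measure on $X=\Omega\times\T$.
For $x=(\omega,\theta)$ and $t\in\R$ we write $x+t:=(\omega,\theta+t)$ and $T_tf(x):=f(x+t)$.
Fix random variables $\xi_\lambda$ with $|\xi_\lambda|=1$.
The functions $\phi_\lambda(x):=\xi_\lambda(\omega)e^{2\pi i\lambda\theta}$, $\lambda\in\Z$, are orthonormal, and $V_\Lambda$ denotes the closed span of those with $\lambda\in\Lambda$.

It is important that the next lemma loses only a polynomial factor. We obtain this from the volume sampling argument of Deshpande, Rademacher, Vempala and Wang \cite{DRVW}.

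\begin{Lem}\label{approx}
Let $f\in V_\Z$, $\tau>0$, $I=[-8\tau,8\tau]$, and let $m$ be a positive integer.
Suppose that a subspace $W\subset L^2(X)$ with $\dim W\le m/8$ satisfies $\dist(T_tf,W)\le\eta$ for all $|t|\le\tau$.
Then there is a space $U'$, spanned by at most $m$ exponentials with real frequencies, such that the orthogonal projections $p_x$ of $f(x+\cdot)$ onto $U'$ in $L^2(I)$ satisfy
\[
\int_X\av{|f(x+\cdot)-p_x|^2}{I}\,d\m(x)\le(m+1)\eta^2 .
\]
\end{Lem}

\begin{proof}
Equip $I$ with the normalized measure.
For $t\in I$, the function $T_tf$ is within $\eta$ of the space $\sum_{j=-4}^3T_{(2j+1)\tau}W$.
So the kernel $f(x+t)$ is within $\eta$, in $L^2(X\times I)$, of a kernel of rank at most $m$.
The squares $s_1\ge s_2\ge\cdots$ of its singular values therefore satisfy $\sum_{j>m}s_j\le\eta^2$.

Write $f=\sum c_\lambda\phi_\lambda$ and $v_\lambda(t)=c_\lambda e^{2\pi i\lambda t}$, so that $f(x+t)=\sum\phi_\lambda(x)v_\lambda(t)$.
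The $s_j$ are the eigenvalues of the Gram matrix $G$ of the vectors $v_\lambda\in L^2(I)$, and the integral to be estimated equals $\sum_\lambda\dist(v_\lambda,U')^2$.
If the $v_\lambda$ span a space of dimension at most $m$, we take it as $U'$.

Otherwise let $\sigma_k=\sum_{\#S=k}\det G_S$ be the sum of the principal minors of order $k$. This is the $k$-th elementary symmetric function of $(s_j)$, and $\sigma_m>0$.
With $U_S=\operatorname{span}\{v_\lambda\}_{\lambda\in S}$ we have
\[
\sum_{\#S=m}\det G_S\sum_\lambda\dist(v_\lambda,U_S)^2=(m+1)\sigma_{m+1}\le(m+1)\sigma_m\sum_{j>m}s_j ,
\]
because the largest index in each monomial of $\sigma_{m+1}$ exceeds $m$.
Hence $U'=U_S$ works for some $S$.
\end{proof}

After rescaling, the lemma applies to square integrable periodic functions of any period.

\section{Estimates for sublevel sets of exponential polynomials}\label{local}

\subsection{Sublevel sets of density at least one half}

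Put $b_n:=1+n\log(2A)$.

\begin{Prop}\label{key}
For every $\alpha\in(0,1)$ there is $D\ge1$ with the following property.
If $p\in\E_n$ and a bounded interval $I$ satisfy
\[
|I\cap\{|p|\le1\}|\ge\frac{|I|}{2}\qquad\text{and}\qquad\av{\psi(|p|)}{I}\le\frac{1}{Dn^{1+\alpha}},
\]
then $\sup_{\frac12I}|p|\le C_0n$.
\end{Prop}

\begin{proof}
We may assume $I=[-2,2]$. Put $g:=\psi(|p|)\one_I$.
Theorem \ref{Turan} gives $|p|\le(2A)^n$ on $I$, and therefore
\begin{align}\label{holes}
\one_{\{|p|>1\}}\le b_ng\qquad\text{on } I.
\end{align}
Let $n_0=n_0(\alpha)$ be large and take $D=8b_{n_0}$.
For $n\le n_0$ we wish to use Lemma \ref{pointwise}(iii), so we enlarge this choice to $D=8n_0b_{n_0}$. The assertion for $n\le n_0$ then follows from \eqref{holes}.

Let $n>n_0$ and assume the assertion for all smaller orders. Set
\[
\delta:=n^{-\alpha/2},\qquad\kappa:=\frac{2000}{Dn^{1+\alpha}},\qquad m:=\lceil C_2\delta n\log n\rceil,\qquad L:=C_3\log n,
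\]
where the absolute constants $C_2,C_3$ are fixed in Steps 2 and 4.
We have $m^{1+\alpha}\le Cn^{1+\alpha/2-\alpha^2/2}\log^2n$. So $n_0$ can be chosen, independently of $D\ge1$, such that
\begin{align}\label{parameters}
\delta\le\frac12,\qquad m<n,\qquad\frac{b_n\kappa}{\delta}\le\frac12,\qquad\frac{L\kappa}{\delta}\le\min\left\{\frac{1}{16n},\frac{1}{Dm^{1+\alpha}}\right\}.
\end{align}

{\bf Step 1.} We choose a family of intervals.
Let $\mathcal{M}$ be the centered Hardy--Littlewood maximal operator on $\R$, which satisfies $|\{\mathcal{M}u>s\}|\le2\|u\|_1/s$.
Since $\|g\|_1\le\kappa/500$, the set $O=\{\mathcal{M}g>\kappa\}$ has measure at most $1/250$, and $|\{\mathcal{M}\one_O>1/20\}|<1/4$.
Choose $a\in[-3/2,-5/4]$ and $b\in[5/4,3/2]$ at which $\mathcal{M}\one_O\le1/20$.

Below, $\tau$ ranges over the numbers $2^{-k}$, $k\ge8$.
The set $O$ meets each of $B(a,40\tau)$ and $B(b,40\tau)$ in measure at most $4\tau$. Hence we can choose
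\[
a_\tau\in[a+32\tau,a+40\tau]\setminus O,\qquad a'_\tau\in[b-40\tau,b-32\tau]\setminus O .
\]
The intervals $J_\tau:=[a_\tau,a'_\tau]$ satisfy $[-1,1]\subset J_\tau\subset[-3/2,3/2]$ and $J_{2\tau}\subset[a_\tau+8\tau,a'_\tau-8\tau]$. Put
\[
M_\tau:=\left\{y\in J_\tau ~\Big|~ \av{g}{B(y,4\tau)}>\kappa/\delta\right\}.
\]
The endpoints of $J_\tau$ do not belong to $M_\tau$. We claim that for every $\tau$,
\begin{align}\label{claim}
\sup_{B(y,\tau)}|p|\le C_0n\qquad\text{for all } y\in J_\tau\setminus M_\tau .
\end{align}
For $\tau=2^{-8}$ the set $M_\tau$ is empty, because $32\|g\|_1\le\kappa$. So the claim implies the proposition.

If $y\in J_\tau\setminus M_\tau$, then \eqref{holes} and \eqref{parameters} show that $|p|\le1$ on at least half of $B(y,4\tau)$.
By uniform continuity, \eqref{claim} holds for all sufficiently small $\tau$.
We now assume \eqref{claim} for some $\tau\le2^{-9}$ and prove it for $2\tau$.

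{\bf Step 2.} We show that the translates of $p$ are close to a space of small dimension.
If $y\in[a_\tau,a_\tau+\tau]$, then $\av{g}{B(y,4\tau)}\le\frac54\mathcal{M}g(a_\tau)\le\kappa/\delta$, so $y\notin M_\tau$.
For $r\ge\tau$, Markov's inequality and Fubini's theorem give
\[
|M_\tau\cap[a_\tau,a_\tau+r]|\le\frac{\delta}{\kappa}\int_{B(a_\tau,r+4\tau)}g\le10\delta r .
\]
Thus this bound holds for all $r>0$, and likewise at the other endpoint.
Let $U$ be a span of $n$ exponentials containing $p$. By Lemma \ref{pointwise}(i) and (ii),
\[
\int_{M_\tau}k_{J_\tau}\le20\delta\int_0^3\min\left\{\frac nr,C_1n^2\right\}dr=20\delta n\,(1+\log(3C_1n))\le\frac{m}{16}
\]
for a suitable $C_2$.

The left hand side is the trace of the quadratic form $u\mapsto\int_{M_\tau}|u|^2$ on $U\subset L^2(J_\tau)$, whose eigenvalues lie in $[0,1]$.
Let $W$ be the span of the eigenvectors with eigenvalue greater than $1/2$. Then $\dim W\le m/8$ and
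\[
\dist(u,W)^2\le2\int_{J_\tau\setminus M_\tau}|u|^2,\qquad u\in U .
\]
Taking $u=p(\cdot+t)$ and using \eqref{claim}, we get $\dist(p(\cdot+t),W)\le\sqrt6\,C_0n$ for $|t|\le\tau$.

{\bf Step 3.} We approximate $p$ locally by elements of $\E_m$.
Let $h$ be the periodic extension of the restriction of $p$ to $[a_\tau,a'_\tau)$.
For $|t|\le\tau$, the functions $h(\cdot+t)$ and $p(\cdot+t)$ differ on a subset of $J_\tau$ of measure at most $\tau$.
On that subset both take values of $p$ on $B(a_\tau,\tau)\cup B(a'_\tau,\tau)$, so both are bounded by $C_0n$ by \eqref{claim}.
Hence $\dist(h(\cdot+t),W)\le3C_0n$ in $L^2(J_\tau)$, and this remains true for the normalized measure.

Apply Lemma \ref{approx} to $h$. Let $I'=[-8\tau,8\tau]$, let $p_y\in\E_m$ be the projection of $p(y+\cdot)$ onto the resulting space $U'$ in $L^2(I')$, and put $\rho(y,t):=p(y+t)-p_y(t)$.
For $y\in J_{2\tau}$ we have $h(y+\cdot)=p(y+\cdot)$ almost everywhere on $I'$. Therefore the mean of $|\rho|^2$ over $J_{2\tau}\times I'$ is at most $Cn^3$.

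Since $U'$ does not depend on $y$, we have $\rho(\cdot,t)\in\E_n$ for each $t$. Also $\rho(y,\cdot)\in\E_{2n}$ for each $y$.
Applying Lemma \ref{pointwise}(ii) in both variables, we obtain
\begin{align}\label{uniform}
|p(y+t)-p_y(t)|\le K:=Cn^4\qquad\text{for all } y\in J_{2\tau},\ t\in I'.
\end{align}

{\bf Step 4.} We use the induction hypothesis.
For complex numbers $u,v$ and $K\ge1$,
\begin{align}\label{compare}
|u-v|\le K\quad\Longrightarrow\quad\psi\left(\frac{|v|}{2K}\right)\le(1+\log(4K))\,\psi(|u|).
\end{align}
Indeed, if $|v|>2K$ then $1<|u|\le2|v|$, and so $1+\log|u|\le(1+\log(4K))(1+\log(|v|/2K))$.
Fix $C_3$ such that $L\ge1+\log(4KC_0n)$.

Let $y\in J_{2\tau}\setminus M_{2\tau}$ and $w:=p_y/(2K)\in\E_m$.
As noted in Step 1, $|p|\le1$ on at least half of $B(y,8\tau)$. By \eqref{uniform}, $|w|\le1$ on at least half of $I'$.
By \eqref{compare} and \eqref{parameters},
\[
\av{\psi(|w|)}{I'}\le\frac{L\kappa}{\delta}\le\frac{1}{Dm^{1+\alpha}} .
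\]
The induction hypothesis gives $|w|\le C_0m$ on $[-4\tau,4\tau]$, and hence $|p|\le3KC_0n$ on $B(y,4\tau)$.
It follows that $\one_{\{|p|>1\}}\le Lg$ on this interval. So the density of $\{|p|>1\}$ in it is at most $2L\kappa/\delta\le1/(8n)$.
Lemma \ref{pointwise}(iii) now gives $|p|\le C_0n$ on $B(y,2\tau)$, which is \eqref{claim} for $2\tau$.
\end{proof}

\subsection{Proof of Theorem \ref{MT0}}

\begin{proof}[Proof of Theorem \ref{MT0}]
Let $S=I\cap\{|p|\le1\}$.
If $|S|<|I|/2$, then by \eqref{doubling} the set $I\cap\{1<|p|\le(2A)^n\}$ has measure at least $|S|$. Since $\psi(|p|)\ge1/b_n$ on this set, the second alternative holds.

If $|S|\ge|I|/2$, then $|p|\le(2A)^n$ on $I$. By Proposition \ref{key}, either $\sup_{\frac12I}|p|\le C_0n$ or $|I|\le Dn^{1+\alpha}\int_I\psi(|p|)$.
\end{proof}

\begin{Rem}
Proposition \ref{key} gives a Remez inequality whose logarithm is linear in the dilation parameter.
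Suppose that $p\in\E_n$ and $|I\cap\{|p|>1\}|\le\varepsilon|I|$ with $0<\varepsilon\le1/2$.
Then $\int_0^\infty\av{\psi(e^{-s}|p|)}{I}ds\le\varepsilon\log b_n$. So the proposition applies to $e^{-s}p$ for some $s\le\varepsilon Dn^{1+\alpha}\log b_n$, and
\[
\sup_{\frac12I}|p|\le C_0n\exp\left(\varepsilon Dn^{1+\alpha}\log b_n\right).
\]
Related estimates are due to Nazarov \cite{N3} for integer frequencies on the whole circle, and to Borwein and Erd\'elyi \cite{BE} for sums of real exponentials.
\end{Rem}

\section{Estimates for sublevel sets of lacunary series}\label{global}

The inequalities in Theorems \ref{MT1} and \ref{MT2} pass to limits in $L^2$, so in this section $\Lambda$ is finite.
For $F\subset X$ with $\m(F)>0$, let $d(F)$ be the number of eigenvalues smaller than $\m(F)/2$ of the quadratic form $u\mapsto\int_F|u|^2d\m$ on $V_\Lambda$.
Lacunarity will be used only through bounds on $d(F)$.

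\subsection{Choice of the scale}

This subsection is a variant of Nazarov's small shift argument \cite{N1}.
Let $f\in V_\Lambda$, $E:=\{|f|\le1\}$ and $\mu:=\m(E)>0$. For $\beta\in(0,1/2]$ and $\tau>0$ put
\[
Z_\tau:=\left\{x\in X ~\Big|~ \left|\{t\in[-2\tau,2\tau] : x+t\notin E\}\right|\le\beta\tau\right\}.
\]

\begin{Def}
Let $N\ge\log(2/\mu)$ be an integer. The pair $(N,\beta)$ is {\it admissible} if, whenever $\m(Z_\tau)\ge\mu/2$ and $t_0,\dots,t_N\in[-\tau,\tau]$, there are a set $F$ of positive measure and a set $S\subset\{0,\dots,N\}$ such that $\#S>d(F)$ and $F+t_j\subset E$ for all $j\in S$.
\end{Def}

\begin{Lem}\label{scale}
If $(N,\beta)$ is admissible, then either $\|f\|_2\le e^{CN}$, or there are $\tau>0$ and functions $p_x\in\E_{8N}$ such that, with $I=[-8\tau,8\tau]$,
\begin{align}\label{scale-eq}
\m(Z_{2\tau})<\frac\mu2\qquad\text{and}\qquad\int_X\av{|f(x+\cdot)-p_x|^2}{I}\,d\m(x)\le144N^3 .
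\end{align}
\end{Lem}

\begin{proof}
By the Lebesgue density theorem, almost every point of $E$ lies in $Z_\tau$ for all small $\tau$.
Let $\tau$ be the largest of the numbers $1,\frac12,\frac14,\dots$ with $\m(Z_\tau)\ge\mu/2$.

Given $t_0,\dots,t_N\in[-\tau,\tau]$, take $F$ and $S$ as in the definition.
Some combination $u=\sum_{j\in S}a_jT_{t_j}f$ with $\max|a_j|=1$ is orthogonal to the $d(F)$ exceptional eigenvectors. Then
\[
\frac{\m(F)}{2}\|u\|_2^2\le\int_F|u|^2\,d\m\le(N+1)^2\m(F),
\]
so $\|u\|_2\le4N$.
Thus one of the $N+1$ vectors $T_{t_j}f$ is within $4N$ of the span of the others.

Choose $t_1,\dots,t_N\in[-\tau,\tau]$ maximizing the Gram determinant of $T_{t_1}f,\dots,T_{t_N}f$. Let $\Delta$ be the maximum and $W$ the span of these vectors.
By the previous paragraph, adding any $T_tf$ with $|t|\le\tau$ gives a Gram determinant at most $(4N)^2\Delta$.
If $\Delta>0$, this means that $\dist(T_tf,W)\le4N$.
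If $\Delta=0$, these translates span a space of dimension less than $N$, and we take that space as $W$.
Lemma \ref{approx} with $m=8N$ now gives the second inequality in \eqref{scale-eq}.
If $\tau<1$, the first holds by the choice of $\tau$.

Suppose that $\tau=1$. Choose $x\in Z_1$ with $\av{|f(x+\cdot)-p_x|^2}{I}\le\sigma^2:=288N^3/\mu$.
We have $|f(x+t)|\le1$ on a subset of $I$ of measure at least $3$, and $|f(x+t)-p_x(t)|\le4\sigma$ outside a set of measure $1$.
By Theorem \ref{Turan}, $\sup_I|p_x|\le5\sigma(8A)^{8N}$.
Parseval's identity gives $\av{|f(x+\cdot)|^2}{I}=\|f\|_2^2$. Since $1/\mu\le e^N$, we conclude that $\|f\|_2\le e^{CN}$.
\end{proof}

In the second alternative of the lemma we put, for a number $K\ge1$,
\[
E_x:=\{t\in I ~|~ x+t\in E\},\qquad Y_x:=\{t\in I ~|~ |f(x+t)-p_x(t)|>K\}.
\]
Then
\begin{align}\label{averages}
\int_X\frac{|E_x|}{|I|}\,d\m=\mu,\qquad\int_X\frac{|Y_x|}{|I|}\,d\m\le\frac{144N^3}{K^2},
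\end{align}
and by the definition of $Z_{2\tau}$,
\begin{align}\label{room}
\left|\tfrac12I\setminus E_x\right|>\frac{\beta}{8}|I|\qquad\text{for } x\notin Z_{2\tau}.
\end{align}

\subsection{Proof of Theorem \ref{MT1}}

Here $X=\T$ and $\Lambda$ satisfies \eqref{zygmund}. We fix $\alpha\in(0,1)$, and constants may depend on $\alpha$.
We first prove an isoperimetric type inequality for one sublevel set, and then integrate it over the levels.

\begin{Prop}\label{isoperimetric}
Let $f\in V_\Lambda$, $\mu=\m(\{|f|\le1\})>0$ and $N=\lceil16R/\mu\rceil$. Then either $\|f\|_2\le e^{CN}$ or
\[
\mu\le CN^{1+\alpha}\log N\int_{\{|f|\le e^{CN}\}}\psi(|f|)\,d\m .
\]
\end{Prop}

\begin{proof}
In the basis $(\phi_\lambda)$, the form $\int_F|u|^2$ has diagonal entries $\m(F)$, and its other entries are Fourier coefficients of $\one_F$ at differences of frequencies.
By \eqref{zygmund} and Parseval's identity, the off-diagonal part has squared Hilbert--Schmidt norm at most $R\,\m(F)$. Hence $d(F)\le4R/\m(F)$.

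Take $\beta=1/(N+1)$. Suppose that $\m(Z_\tau)\ge\mu/2$ and $t_0,\dots,t_N\in[-\tau,\tau]$, and let $F=\bigcap_j(E-t_j)$.
For $x\in Z_\tau$, the set of $s\in[-\tau,\tau]$ with $x+s\notin F$ has measure at most $(N+1)\beta\tau=\tau$.
By Fubini's theorem $\m(F)\ge\mu/4$, so $d(F)\le N$.
Thus $(N,\beta)$ is admissible, and we may assume \eqref{scale-eq}.

Put $n=8N$ and $G=\max\{8/\beta,\,1+D_\alpha n^{1+\alpha}\}\le CN^{1+\alpha}$.
Since $1/\mu\le N$, we can take $K=CN^3$ with $144N^3G/K^2\le\mu/4$. Let
\[
L:=1+\log(4KC_0n),\qquad K':=3K\max\{(2A)^n,C_0n\},\qquad\Psi:=\psi(|f|)\one_{\{|f|\le K'\}}.
\]
We claim that for every $x\notin Z_{2\tau}$,
\begin{align}\label{window}
|E_x|\le G\left(|Y_x|+L\int_I\Psi(x+t)\,dt\right).
\end{align}
Apply Theorem \ref{MT0} to $w=p_x/(2K)$.
In the first alternative, $1<|f(x+t)|\le3KC_0n$ on $\frac12I\setminus(E_x\cup Y_x)$. So $L\Psi(x+t)\ge1$ there, and \eqref{window} follows from \eqref{room}.
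In the second alternative, we have $E_x\setminus Y_x\subset\{|w|\le1\}$, and \eqref{compare} gives
\[
\psi(|w(t)|)\one_{\{|w(t)|\le(2A)^n\}}\le\one_{Y_x}(t)+L\Psi(x+t),\qquad t\in I .
\]
This again yields \eqref{window}.

Divide \eqref{window} by $|I|$ and integrate in $x$, using $|E_x|\le|I|$ on $Z_{2\tau}$. By \eqref{averages},
\[
\mu\le\frac\mu2+\frac\mu4+GL\int_X\Psi\,d\m .
\]
It remains to note that $L\le C\log N$ and $K'\le e^{CN}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT1}]
Let $\|f\|_2=1$ and $\Theta(s):=\m(\{|f|\le e^s\})$. This function is non-decreasing and tends to $0$ as $s\to-\infty$.
For $\nu\in(0,1]$, the set $\{s\le0 ~|~ \nu/2<\Theta(s)\le\nu\}$ is a bounded interval. Suppose that it has endpoints $s_0<s_1$.
Then $\m(\{|f|<e^{s_1}\})\le\nu$.

Let $b=CR/\nu$ with a large constant $C$.
For $s_0<s<s_1-b$ we have $\|e^{-s}f\|_2>e^b$, so Proposition \ref{isoperimetric} gives
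\[
\nu\le Cb^{1+\alpha}\log b\int_{\{|f|\le e^{s+b}\}}\psi(e^{-s}|f|)\,d\m .
\]
We integrate over these $s$. Only points with $|f|<e^{s_1}$ contribute, and each contributes at most $\int_0^b(1+v)^{-1}dv=\log(1+b)$. Therefore
\[
s_1-s_0\le b+Cb^{1+\alpha}\log^2b\le C(R/\nu)^{1+2\alpha}.
\]

Now let $E\subset\T$ be any set of positive measure. Summing over $\nu=1,\frac12,\frac14,\dots$ down to $\nu\ge|E|/2$, we find $s\le C(R/|E|)^{1+2\alpha}$ with $\Theta(-s)\le|E|/2$.
Then $\int_E|f|^2\ge e^{-2s}|E|/2$. Since $\alpha$ was arbitrary, the theorem follows.
\end{proof}

\subsection{Proof of Theorem \ref{MT2}}

In this subsection constants may depend on $q$ in Case 1.
We use the Hanson--Wright inequality in the following form (see the proof of \cite[Theorem 1.1]{RV}). If $H$ is a real matrix with zero diagonal and the $\xi_k$ are independent uniform signs, then
\begin{align}\label{HW}
\mathbb{E}\exp\Big(v\sum_{k,l}H_{kl}\xi_k\xi_l\Big)\le\exp\left(Cv^2\|H\|_{\mathrm{HS}}^2\right)\qquad\text{for } |v|\le c/\|H\| .
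\end{align}
It is transferred to lacunary series by the classical device of Riesz products.

\begin{Lem}\label{logdim}
In both cases of Theorem \ref{MT2} there is a constant $B\ge1$ such that $d(F)\le B\log(1/\m(F))$ for all $F$.
\end{Lem}

\begin{proof}
Let $d=d(F)\ge1$, and let $u_1,\dots,u_d$ be orthonormal exceptional eigenvectors. Then
\[
\sum_j|u_j|^2=d+Q,\qquad Q=\sum_{\lambda\ne\lambda'}P_{\lambda\lambda'}\phi_\lambda\overline{\phi_{\lambda'}},
\]
where $P$ is the matrix of an orthogonal projection of rank $d$. In particular $\|P\|\le1$ and $\|P\|_{\mathrm{HS}}^2=d$.
It suffices to prove
\begin{align}\label{mgf}
\int_Xe^{-vQ}\,d\m\le e^{Cv^2d}\qquad\text{for } 0<v\le c .
\end{align}
Indeed, the mean of $Q$ over $F$ is less than $-d/2$. So Jensen's inequality and \eqref{mgf} give $\m(F)e^{vd/2}\le e^{Cv^2d}$, and we choose a small fixed $v$.

In Case 2, \eqref{mgf} follows from \eqref{HW} for each fixed $\theta$.

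In Case 1, choose an integer $r$ with $q^r\ge3$. Call a pair $(\lambda,\lambda')$ distant if $|\lambda|=n_k$ and $|\lambda'|=n_l$ with $|k-l|>2r$.
Write $Q=Q'+Q''$, where $Q''$ is the sum over the distant pairs.
Both parts are real, and by the Cauchy--Schwarz inequality it suffices to prove \eqref{mgf} for each.

For each $k$, at most $C$ pairs occurring in $Q'$ have $\max\{|\lambda|,|\lambda'|\}=n_k$, and they satisfy $(1-1/q)n_k\le|\lambda-\lambda'|\le2n_k$.
So $Q'$ is a sum of at most $C$ series $\sum_ja_j\cos(2\pi m_j\theta+\gamma_j)$ with $m_{j+1}\ge3m_j$ and $\sum a_j^2\le d$.
In such a series, products of distinct cosines have mean zero.
The inequality $e^{ay}\le\cosh a+y\sinh a$ for $|y|\le1$ therefore bounds its exponential moment by $\prod_j\cosh(va_j)\le e^{v^2d/2}$.
H\"older's inequality gives \eqref{mgf} for $Q'$.

The matrix of $Q''$ is obtained from $P$ by deleting the row and column of $\lambda=0$, and then at most $C$ entries in each row and column. Hence its operator norm is at most $C$.
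Assign independent uniform labels in $[0,1]$ to all integers, and let $S$ be the set of $k$ whose label is the largest in $[k-r,k+r]$.
Distinct elements of $S$ differ by more than $r$, and $\mathbb{P}(k,l\in S)=(2r+1)^{-2}$ when $|k-l|>2r$.
Thus $Q''=(2r+1)^2\,\mathbb{E}Q_S$, where $Q_S$ is the part of $Q''$ with $k,l\in S$.
By Jensen's inequality it suffices to treat $Q_S$ for a fixed $S$, which we may take finite.

For signs $\xi=(\xi_k)$, let $Q_S^\xi$ be obtained by multiplying the terms of $Q_S$ by $\xi_k\xi_l$.
The Riesz product $\varrho_\xi=\prod_{k\in S}(1+\xi_k\cos2\pi n_k\theta)$ is a probability density, and its Fourier coefficient at $\pm n_k\pm n_l$ is $\xi_k\xi_l/4$ for distinct $k,l\in S$.
So $Q_S=4\varrho_\xi*Q_S^\xi$, and Jensen's inequality gives $\int e^{-vQ_S}\le\int e^{-4vQ_S^\xi}$.
For fixed $\theta$, $Q_S^\xi(\theta)$ is a real quadratic form in $\xi$ with zero diagonal, operator norm at most $C$ and squared Hilbert--Schmidt norm at most $4d$.
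Averaging over $\xi$ and applying \eqref{HW} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT2}]
Choose $\beta\in(0,1/2]$ so small that $h:=-\beta\log\beta-(1-\beta)\log(1-\beta)$ satisfies $Bh\le1/4$.
Let $f\in V_\Lambda$, $\mu=\m(\{|f|\le1\})>0$ and $N=\lceil4B\log(8/\mu)\rceil$.

We check that $(N,\beta)$ is admissible. Suppose that $\m(Z_\tau)\ge\mu/2$ and $t_0,\dots,t_N\in[-\tau,\tau]$, and put $\ell(y):=\#\{j ~|~ |f(y+t_j)|>1\}$.
For $x\in Z_\tau$, the mean of $\ell(x+s)$ over $|s|\le\tau$ is at most $\beta(N+1)/2$.
By Markov's inequality and Fubini's theorem, $\m(\{\ell\le\beta(N+1)\})\ge\mu/4$.
There are at most $e^{h(N+1)}$ subsets of $\{0,\dots,N\}$ of size at most $\beta(N+1)$.
Hence there is $S$ with $\#S\ge(N+1)/2$ such that $F=\bigcap_{j\in S}\{|T_{t_j}f|\le1\}$ has measure at least $e^{-h(N+1)}\mu/4$.
By Lemma \ref{logdim},
\[
d(F)\le B\log\frac4\mu+Bh(N+1)<\frac{N+1}{2}\le\#S .
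\]

Suppose that the second alternative of Lemma \ref{scale} holds, and choose $1\le K\le e^{CN}$ with $144N^3/K^2\le\beta\mu/96$.
Put $K'=3K(2A)^{8N}$. Applying \eqref{doubling} to $p_x/(2K)$, we obtain
\[
|\{t\in I ~|~ |f(x+t)|\le K'\}|\ge\min\{|I|,2|E_x|\}-3|Y_x| .
\]
The minimum is always at least $|E_x|$. By \eqref{room}, it is at least $(1+\beta/8)|E_x|$ for $x\notin Z_{2\tau}$.
Integrating in $x$ and using \eqref{averages}, we get $\m(\{|f|\le K'\})\ge\mu+\beta\mu/16-\beta\mu/32$.

Now let $\|f\|_2=1$, $\Theta(s)=\m(\{|f|\le e^s\})$, $\nu\in(0,1]$ and $b=C\log(2/\nu)$.
Applying the above to $e^{-s}f$ shows that
\[
\Theta(s)\ge\nu\ \text{ and }\ s<-b\quad\Longrightarrow\quad\Theta(s+b)\ge\left(1+\frac{\beta}{32}\right)\Theta(s).
\]
Since $\Theta\le1$, this can be iterated at most $C\log(2/\nu)$ times. So $\Theta(s)\ge\nu$ implies $s\ge-C\log^2(2/\nu)$.
Given a set $E$ of positive measure, take $\nu=\m(E)/2$. Then $|f|\ge\exp(-C\log^2(2/\m(E)))$ on at least half of $E$, which proves the theorem.
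\end{proof}

\section{Functional inequalities related to the logarithm}\label{final}

\subsection{Integrability of $\log|f|$}

Theorem \ref{Nazarov} shows that $|\log|f||^\gamma$ is integrable for $\gamma<1/2$. Our results give the following.

\begin{Cor}\label{log}
Let $\|f\|_2=1$.
\begin{itemize}
\item[(i)] In the setting of Theorem \ref{MT1}, $\int_\T|\log|f||^\gamma\le C(\gamma,R)$ for every $\gamma\in(0,1)$.
\item[(ii)] In the setting of Theorem \ref{MT2}, $\int\exp(c|\log|f||^{1/2})\,d\m\le C$, where $c,C>0$ depend only on $q$ in Case 1 and are absolute in Case 2.
\end{itemize}
\end{Cor}

\begin{proof}
Apply the theorems to $E=\{|f|\le e^{-s}\}$, $s>0$.
The measure of this set is at most $C_\alpha Rs^{-1/(1+\alpha)}$ in case (i), and at most $2e^{-c'\sqrt s}$ in case (ii).
The set $\{|f|\ge e^s\}$ has measure at most $e^{-2s}$. Integration in $s$ gives both assertions.
\end{proof}

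\subsection{Optimality of the exponents}

We use the standard examples with a zero of high order (compare \cite{NNS}).
Let $\Lambda\subset[1,M]$ consist of $N\ge2$ integers. There is $f\in L^2_\Lambda$ with $\|f\|_2=1$ vanishing to order $N-1$ at $0$, and Taylor's formula gives
\begin{align}\label{taylor}
|f(\theta)|\le\sqrt N\,\frac{(2\pi M|\theta|)^{N-1}}{(N-1)!}.
\end{align}

For a prime $N$, the Erd\H{o}s--Tur\'an set \cite{ET}
\[
\Lambda_N=\{2Nk+(k^2\bmod N) ~|~ 1\le k\le N\}\subset[1,3N^2]
\]
satisfies \eqref{zygmund} with $R=1$.
By \eqref{taylor}, $|f|\le\sqrt Ne^{-(N-1)}$ on $E=\{|\theta|\le1/(300N)\}$.
So the constant in \eqref{uniq} is at least $\exp(c/|E|)$ for large $N$, and Corollary \ref{log}(i) fails for $\gamma>1$.

One spectrum can serve for all $N$. Take the union of the sets $M_N\Lambda_N$, where each integer $M_N$ is more than twice as large as all earlier elements. This union still satisfies \eqref{zygmund} with $R=1$, and $f(M_N\,\cdot)$ has the same distribution as $f$.

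For $\Lambda=\{1,2,4,\dots,2^{N-1}\}$, \eqref{taylor} gives $|f|\le\sqrt N(\pi2^{-N})^{N-1}$ on $E=\{|\theta|\le4^{-N}\}$.
The constant in \eqref{uniq} is therefore at least $\exp(c\log^2(2/|E|))$ for large $N$.
The Rademacher series with the same coefficients equals $f$ on an event of probability $2^{-N}$.
Hence both cases of Theorem \ref{MT2} are sharp up to the value of $C$.

\end{document}
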